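# The correlation energy of the high-density electron gas in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the leading term of the correlation energy of three-dimensional jellium at high density, with the thermodynamic limit taken first. In Rydberg units, the ground state energy per electron equals $\frac35k_F^2-\frac3{2\pi}k_F+\frac{2}{\pi^2}(1-\ln2)\ln r_s+O(1)$ as $r_s\to0$, where $k_F$ is the Fermi momentum and $r_s$ the Wigner–Seitz radius. This confirms the logarithmic law of Macke and of Gell-Mann and Brueckner, with a remainder of the expected order.

## 1 Introduction and main result

### 1.1 Introduction

Electrons in a uniform neutralizing background form the basic model of a metal, and their energy is the input of the local density approximation. What remains of this energy after subtracting the kinetic and exchange energies of the free Fermi sea is called the correlation energy. Second order perturbation theory gives a divergent value for it. By resumming the perturbation series, Macke [15] and Gell-Mann and Brueckner [8] predicted that, per electron,
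$$e_{\rm corr}(r_s)=\frac{2}{\pi^2}(1-\ln2)\ln r_s+O(1)\qquad\text{as }r_s\to0. \tag{1.1}$$

Much less has been proved. The thermodynamic limit was constructed by Lieb and Narnhofer [14]. Building on a method of Bach [1], Graf and Solovej [11] showed that $|e_{\rm corr}|\le C_\eta r_s^{-4/5-\eta}$ for every $\eta>0$, which establishes the exchange term.

The correlation energy has since been computed in the mean-field regime, for regular potentials in [3, 12] and for the Coulomb potential by Christiansen, Hainzl and Nam [4, 5]. In that regime the side of the box is comparable to the screening length. In infinite volume, Benedikter, Lill, Porta and Schlein [2] recently obtained an upper bound on the correlation energy of a dense Fermi gas whose coupling is weaker than that of jellium by a factor of order $r_s$.

The purpose of this article is to prove (1.1) for jellium itself, with the volume sent to infinity at fixed density.

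### 1.2 The model

Let $\Lambda$ be a cube and $\varrho=N/|\Lambda|$. In Rydberg units the Hamiltonian is
$$H_N=-\sum_{i=1}^N\Delta_i+\sum_{i<j}\frac2{|x_i-x_j|}-\sum_{i=1}^N\int_\Lambda\frac{2\varrho\,dy}{|x_i-y|}+\iint_{\Lambda^2}\frac{\varrho^2\,dx\,dy}{|x-y|}.$$
It acts on $\bigwedge^NL^2(\Lambda;\mathbb C^2)$, with Dirichlet boundary conditions. Put $k_F=(3\pi^2\varrho)^{1/3}$ and $r_s=(4\pi\varrho/3)^{-1/3}$. By [14], the limit
$$e(r_s)=\lim_{N\to\infty}N^{-1}\inf\operatorname{spec}H_N$$
exists at every fixed $\varrho$.

### 1.3 Main theorem

**Theorem 1** (Correlation energy of the high-density electron gas). *There is a constant $C$ such that, for all sufficiently small $r_s$,*
$$\Big|\,e(r_s)-\frac35k_F^2+\frac3{2\pi}k_F-\frac2{\pi^2}(1-\ln2)\ln r_s\Big|\le C. \tag{1.2}$$

The next term is predicted in [8] to be a nonzero constant, so the order of the remainder should be optimal. We do not determine this constant.

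Our upper bound resembles the treatment of the two-dimensional Bose gas by Mayer and Seiringer [16], and we follow them in changing boundary conditions. They multiply an ideal gas state on a torus by a product of two-body correlation factors, cut off at an intermediate length, and transfer the result to a Dirichlet box. The cutoff enters the main term only through a logarithm. It can therefore be placed where crude estimates control all many-body effects.

The same mechanism applies to (1.1). We cut off the pair correlations at a small multiple of the screening length, and then no resummation is needed. In [16] the norm of the correlated state is controlled by taking the box small, and the walls of such a box would cost too much in our problem. We use instead an identity from which the norm cancels. The corresponding completion of a square gives the lower bound.

## 2 Proof of the main theorem

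### 2.1 Outline of the proof strategy

We measure lengths in units of $k_F^{-1}$ and energies in units of $k_F^2$. The density becomes $\varrho_0=1/(3\pi^2)$ and the pair potential becomes $\alpha/|x|$, with $\alpha=2/k_F$. Let $\mathcal E(\alpha)$ be the energy per unit volume and let $\sigma=\ln(1/\alpha)$. Then (1.2) is equivalent to
$$\mathcal E(\alpha)=\frac1{5\pi^2}-\frac\alpha{4\pi^3}-c_*\alpha^2\sigma+O(\alpha^2),\qquad c_*=\frac{1-\ln2}{6\pi^4}. \tag{2.1}$$
The momentum cutoff is
$$m=(\alpha/g)^{1/2},$$
where $g\in(0,1]$ is a small number fixed at the end.

After collecting some operator estimates, we reduce both bounds to a torus. For the upper bound we apply to the Fermi sea one correlation factor for each pair of electrons. The main difficulty is to show that this creates no large charge fluctuations at long wavelengths. For the lower bound we discard the momentum transfers below $m$ by positivity and complete a square. The errors are absorbed by the kinetic energy of the excitations near the Fermi surface.

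Several tools come from earlier work. The exponential form of the trial state is the ansatz of Coester and Kümmel [6]. Completing the square with an operator cubic in the fermion fields is taken from [5, 9]. Lemma 1 is a form of the position space estimates used for dilute Fermi gases in [7, 9]. Lemma 2(c) is a volume-independent counterpart of the kinetic estimates of [12]. Its proof combines a patch decomposition, as in [3], with the counting argument behind velocity averaging [10].

Constants denoted by $C$ or implied by $\lesssim$ are universal, while those in $O(\cdot)$ may depend on $g$. We always take $\alpha$ small depending on $g$, and the side $L$ of the torus large depending on $\alpha$. Lattice points can then be counted by volume, since only finitely many regions of momentum space are involved for fixed $\alpha$. A *scale* is a number $q=2^jm$ with $j=0,1,\dots$, and $k\sim q$ means $q\le|k|<2q$.

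### 2.2 Preliminaries

We work in the fermionic Fock space over the torus. A mode $p$ consists of a momentum in $(2\pi/L)\mathbb Z^3$ and a spin. Adding a momentum $k$ to a mode does not change its spin. Modes with $|p|\le1$ are *hole modes*, and the others are *particle modes*. Let $P$ project onto the hole modes, and let $\Omega$ be the state in which exactly these modes are filled.

Set $c_p=a_p$ for particle modes and $c_p=a_p^*$ for hole modes, so that $c_p\Omega=0$. With $\omega(p)=|p^2-1|$,
$$\sum_p(p^2-1)a_p^*a_p=\sum_{|p|\le1}(p^2-1)+H_0,\qquad H_0=\sum_p\omega(p)c_p^*c_p .$$
We put $\varepsilon(p)=\omega(p)+\alpha$. For a normalized vector $\psi$ we write
$$n_p=\|c_p\psi\|^2,\qquad n=\sum_pn_p,\qquad M=\sum_p\min\{\varepsilon(p),m\}\,n_p .$$

Let $S_k$ be the one-body operator that maps the mode $p$ to $p-k$. For $k\ne0$ we decompose the density operator as
$$\rho_k=d\Gamma(S_k)=b_k+b_{-k}^*+D_k,\qquad b_k=d\Gamma(PS_kP^\perp),\quad D_k=d\Gamma(PS_kP+P^\perp S_kP^\perp).$$
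Let $\mathcal L_k$ be the set of particle modes $p$ for which $p-k$ is a hole mode. For a real function $f$ of the momentum and a real even function $U$, define
$$b_k^f=\sum_{p\in\mathcal L_k}f(p)f(p-k)\,c_{p-k}c_p,\qquad Q[U,f]=\frac1{2L^3}\sum_{k\neq0}U(k)\,b_k^fb_{-k}^f .$$
In particular $b^1_k=b_k$.

We have $\langle[b_k,b_k^*]\rangle_\psi=|\mathcal L_k|-\theta_k$, where $\theta_k=\sum_{p\in\mathcal L_k}(n_p+n_{p-k})\in[0,n]$. Moreover $[b_{-k},D_k]=0$, since this one-body operator conserves momentum and maps particle modes to hole modes. Expanding the square and using $D_k^*=D_{-k}$, we obtain
$$\frac1{2L^3}\sum_{k\ne0}U(k)\big(\|\rho_k\psi\|^2-|\mathcal L_k|\big)=2\operatorname{Re}\langle Q[U,1]\rangle_\psi+\frac1{2L^3}\sum_{k\ne0}U(k)\big(\|(D_k+2b_k)\psi\|^2-2\|b_k\psi\|^2-\theta_k\big). \tag{2.2}$$

If $A$ is a homogeneous polynomial in the operators $c_p$, we denote by $A_p$ its left derivative with respect to $c_p$. This is the graded commutator of $c_p^*$ with $A$. Higher derivatives are written $A_{pp'}$ and so on. For quartic $A$ and any weight $w$,
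$$\Big[A,\sum_pw(p)c_p^*c_p\Big]=-\sum_pw(p)A_pc_p. \tag{2.3}$$
The left side is obtained from $A$ by multiplying each monomial by the sum of its four weights. For cubic $A$ and $B$, normal ordering gives
$$AB^*=\langle AB^*\rangle_\Omega-B^*A+\sum_pB_p^*A_p-\frac12\sum_{p,p'}B_{pp'}^*A_{pp'}. \tag{2.4}$$

The following consequence of the Pauli principle is what makes our estimates uniform in the volume.

**Lemma 1.** *Let $p$ run over the modes of one spin, and let $a^\#$ stand for $a$ or $a^*$. For any function $f$, any vectors $\Phi_k$ and either sign,*
$$\sum_l\Big\|\sum_pf(p)\,a_p^\#\,\Phi_{l\pm p}\Big\|^2\le\sum_p|f(p)|^2\sum_k\|\Phi_k\|^2 .$$

*Proof.* The operator $A(x)=\sum_pf(p)e^{\mp ipx}a_p^\#$ has norm $\|f\|_{\ell^2}$. The vectors on the left are the Fourier coefficients of $A(x)\sum_ke^{ikx}\Phi_k$. The claim follows from Plancherel's identity. ∎

**Lemma 2.** *Let $|f|\le1$ and $\|\psi\|=1$.*

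*(a) We have $L^{-3}\sum_k\|b_k^f\psi\|^2\lesssim n$.*

*(b) For every scale $q\le4$,*
$$L^{-3}\sum_{k\sim q}\|b_k^f\psi\|^2\lesssim qn,\qquad L^{-3}\sum_{k\sim q}\|(b_k^f)^*\psi\|^2\lesssim qn+q^4L^3 .$$

*(c) For every scale $q\le1$,*
$$L^{-3}\sum_{k\sim q}\|b_k^f\psi\|^2\lesssim(1+q\sigma)\frac qm\,M,\qquad \int_0^\infty\sup_{k\sim q}\,L^{-3}\sum_{p\in\mathcal L_k}e^{-t(\varepsilon(p)+\varepsilon(p-k))}\,dt\lesssim1+q\sigma .$$

*Proof.* Part (a) follows from Lemma 1 with $\Phi_p=f(p)c_p\psi$ on the particle modes, since there are $\lesssim L^3$ hole modes.

If $k\sim q\le4$ and $p\in\mathcal L_k$, then
$$\omega(p)+\omega(p-k)=2(p-k)\cdot k+k^2\lesssim q. \tag{2.5}$$
Thus only $\lesssim qL^3$ modes occur, which gives the first bound in (b). The second follows from $[b_k^f,(b_k^f)^*]\le|\mathcal L_k|\lesssim qL^3$.

For (c), let $E$ run over the numbers $2^j\alpha$ with $j\ge0$ and $E\lesssim q$. Write $b_k^f=\sum_E(b_{k,E}+b'_{k,E})$, where the two terms are defined as follows.

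- In $b_{k,E}$ the particle has $\varepsilon\in[E,2E)$ and the hole has $\varepsilon<2E$.
- In $b'_{k,E}$ the hole has $\varepsilon\in[E,2E)$ and the particle has $\varepsilon<E$.

We treat $b_{k,E}$. For $b'_{k,E}$ the roles of particle and hole are exchanged.

Tile momentum space by cubes $T$ of side $q$, and let $b_{k,E,T}$ be the part of $b_{k,E}$ whose particle lies in $T$. The hole then lies within distance $2q$ of $T$, so it belongs to a set of $\lesssim q^2EL^3$ modes. Lemma 1 gives
$$L^{-3}\sum_{k\sim q}\|b_{k,E,T}\psi\|^2\lesssim q^2\sum_{p\in T,\ E\le\varepsilon(p)<2E}\varepsilon(p)n_p .$$
By (2.5), a contributing $p$ lies within distance $Cq$ of the unit sphere and satisfies $|p\cdot k|/|k|\lesssim E/q+q$. For fixed $k$, therefore, only $\lesssim q^{-2}(E/q+q)$ cubes contribute. The Cauchy–Schwarz inequality in $T$ yields
$$L^{-3}\sum_{k\sim q}\|b_{k,E}\psi\|^2\lesssim(E/q+q)\sum_{E\le\varepsilon(p)<2E}\varepsilon(p)n_p .$$
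Now apply the Cauchy–Schwarz inequality in $E$. We have $\sum_E(E/q+q)\lesssim1+q\sigma$, and $\varepsilon\lesssim(q/m)\min\{\varepsilon,m\}$ whenever $\varepsilon\lesssim q$. This proves the first bound in (c).

The same counting shows that, for fixed $k$, there are $\lesssim(E/q+q)EL^3$ pairs with label $E$. Each has weight at most $e^{-tE}$, which proves the second bound. ∎

We next consider $A=Q[U,f]$. Its second derivatives have the form
$$A_{pp'}=f(p)f(p')\big(A^{\rm dir}_{pp'}+A^{\rm cr}_{pp'}\big). \tag{2.6}$$
In the direct term both derivatives act on the same factor $b^f$. It equals $\pm L^{-3}U(k)b_{-k}^f$ if $\{p,p'\}=\{r,r-k\}$ with $r\in\mathcal L_k$, and it vanishes otherwise.

In the crossed term the derivatives act on different factors:
$$A^{\rm cr}_{pp'}=\pm L^{-3}\sum_kU(k)f(r)f(r')\,c_rc_{r'}.$$
Here $r=p\pm k$ lies on the other side of the Fermi sphere from $p$, and likewise $r'=p'\pm k$ for $p'$. The signs depend only on the types of $p$ and $p'$. We fix $p$ and apply Lemma 1 to the function $r\mapsto U(p-r)f(r)$ and the vectors $f(r')c_{r'}\psi$. For $|f|\le1$ this gives
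$$\sum_{p'}\|A^{\rm cr}_{pp'}\psi\|^2\lesssim nL^{-6}\sum_{r\text{ of type opposite to }p}U(p-r)^2. \tag{2.7}$$

For quartic $A$ we introduce the seminorm
$$\|A\|_\psi^2=\sum_p\|A_p\psi\|^2+\sum_{p,p'}\|A_{pp'}\psi\|^2+\sum_{p,p',p''}\|A_{pp'p''}\psi\|^2 .$$

**Lemma 3.** *Let $q\le4$ be a scale. Suppose that $U$ is supported on $k\sim q$, that $|U|\le4\pi\alpha/q^2$, and that $|f|\le1$. Then $A=Q[U,f]$ satisfies*
$$\|A\|_\psi^2\lesssim(\alpha/q)^2n,\qquad\sum_p\|A_p^*\psi\|^2\lesssim(\alpha/q)^2n+\alpha^2qL^3 .$$

*Proof.* For a particle mode $p$,
$$A_p=-L^{-3}f(p)\sum_kU(k)f(p-k)\,c_{p-k}b^f_{-k},$$
where $p-k$ runs over the $\lesssim qL^3$ hole modes allowed by (2.5). The formula for a hole mode $p$ is analogous. By Lemma 1,
$$\sum_p\|A_p^\#\psi\|^2\lesssim q\,(\alpha/q^2)^2L^{-3}\sum_{k\sim q}\|(b_k^f)^\#\psi\|^2,$$
and Lemma 2(b) gives both bounds on the first derivatives.

Since $|\mathcal L_k|\lesssim qL^3$, the direct part of (2.6) obeys the same bound as $\sum_p\|A_p\psi\|^2$. By (2.7), the crossed part contributes at most
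$$CnL^{-6}\sum_kU(k)^2|\mathcal L_k|\lesssim\alpha^2n. \tag{2.8}$$

Finally, three modes of a monomial determine the fourth, by conservation of momentum and spin. Each third derivative is thus a multiple of a single $c_r$. Summing the squared coefficients at fixed $r$ gives (2.8) again. ∎

The last tool concerns vacuum expectations. Let $A$ and $B$ have the form
$$A=\frac1{2L^3}\sum_{k\ne0}\ \sum_{p\in\mathcal L_k,\ p'\in\mathcal L_{-k}}A(k,p,p')\,c_{p-k}c_p\,c_{p'+k}c_{p'},$$
with real, spin-independent coefficients that are symmetric under $(k,p,p')\to(-k,p',p)$. In our applications the coefficients are bounded, piecewise continuous and $O(k^{-2})$, for fixed $\alpha$. With $k'=p-p'-k$, Wick's theorem gives
$$\lim_{L\to\infty}\frac{\langle AB^*\rangle_\Omega}{L^3}=\frac1{(2\pi)^9}\int dk\int_{\mathcal L_k}\!dp\int_{\mathcal L_{-k}}\!dp'\,A(k,p,p')\big[2B(k,p,p')-B(k',p,p')\big]. \tag{2.9}$$
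In integrals, $\mathcal L_k$ denotes the corresponding subset of $\mathbb R^3$. We write $\lambda=\omega(p)+\omega(p-k)$ and $\lambda'=\omega(p')+\omega(p'+k)$.

**Lemma 4.** *We have $\int_{\mathcal L_k}\lambda^{-1}dp\le2\pi$ for all $k$. Moreover,*
$$\int dk\iint\frac{dp\,dp'}{k^2k'^2(\lambda+\lambda')}<\infty,\qquad \frac2{(2\pi)^9}\int_{|k|\ge m}\!dk\,\Big(\frac{4\pi\alpha}{k^2}\Big)^2\iint\frac{dp\,dp'}{\lambda+\lambda'}=c_*\alpha^2\sigma+O(\alpha^2).$$

*Proof.* Slice $\mathcal L_k$ according to $x=(p-k/2)\cdot k/|k|>0$, so that $\lambda=2|k|x$. The variable $x$ ranges over an interval of length at most $2$, and $x\le1+|k|/2$. Each slice has area at most $2\pi|k|x$, with equality for $x<1-|k|/2$. This proves the first claim.

It also shows that $I(k)=\iint(\lambda+\lambda')^{-1}dp\,dp'$ is bounded, and that for $|k|\le1$
$$I(k)=2\pi^2|k|\int_0^1\!\!\int_0^1\frac{xy}{x+y}\,dx\,dy+O(k^2)=\frac{4\pi^2}3(1-\ln2)|k|+O(k^2).$$
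The last integral in the lemma therefore equals $\frac{1-\ln2}{3\pi^4}\alpha^2\ln(1/m)+O(\alpha^2)$, and $\ln(1/m)=\sigma/2+O(1)$.

In the remaining integral, exchanging the two holes exchanges $k$ and $k'$. We may thus assume $|k'|\ge|k|$. Then $\int k'^{-2}dp'\lesssim\min\{1,k^{-2}\}$, and finiteness follows from the first claim. ∎

### 2.3 Changing boundary conditions

We split $\alpha/|x|=v(x)+W(x)$, where $v(x)=\alpha e^{-\alpha|x|}/|x|$. Then
$$\hat v(k)=\frac{4\pi\alpha}{k^2+\alpha^2},\qquad\hat W(k)=\frac{4\pi\alpha^3}{k^2(k^2+\alpha^2)},\qquad W(0)=\alpha^2 .$$
For $N$ particles on the torus, let
$$H^{\rm per}=\sum_pp^2a_p^*a_p+\frac1{2L^3}\sum_{k\ne0}\hat v(k)(\rho_k^*\rho_k-N).$$
Replacing the Coulomb potential by $v$ changes the exchange energy by at most $W(0)/2$ per particle. Hence
$$\lim_{L\to\infty}L^{-3}\langle H^{\rm per}\rangle_\Omega=\frac1{5\pi^2}-\frac\alpha{4\pi^3}+O(\alpha^2). \tag{2.10}$$

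**Lemma 5.** *(a) Along a sequence of tori with $N/L^3\to\varrho_0$,*
$$\mathcal E(\alpha)\ge\liminf L^{-3}\inf\operatorname{spec}H^{\rm per}-C\alpha^2 .$$

*(b) Let $\psi=\psi_L$ be normalized, translation invariant $N$-particle vectors with $N/L^3\to\varrho_0$ and kinetic energy $O(L^3)$. Then*
$$\mathcal E(\alpha)\le\limsup L^{-3}\Big(\langle H^{\rm per}\rangle_\psi+CL^{-3}\sum_{k\ne0}\hat W(k)\|\rho_k\psi\|^2\Big).$$

*Proof.* (a) Consider the Dirichlet problem in a cube of side $L_0$. Since $\hat W\ge0$, the total contribution of $W$, including the background, is at least $-NW(0)/2$. The terms of $v$ that involve the background sum to at least $-\frac12\varrho_0N\hat v(0)-o(N)$.

Embed the cube in the torus of side $L=L_0+\sqrt{L_0}$. Replacing $v$ by its periodization changes the pair energy by $o(1)$. The Fourier mode $k=0$ of the pair energy cancels the background terms up to $o(N)$, and what remains is $H^{\rm per}$.

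(b) We use the isometry of [17], in the periodic form of [16, Sec. 2.3]. Let $d=L^{1/4}$. Choose a smooth even function $h_1\geq0$ with the following properties:

- $h_1(s)=1$ for $|s|\le L/2-d$, and $h_1(s)=0$ for $|s|\ge L/2+d$;
- $\sum_{j\in\mathbb Z}h_1(s+jL)^2=1$;
- $|h_1'|\lesssim d^{-1}$ and $|h_1''|\lesssim d^{-2}$.

Put $h=h_1^{\otimes3}$ and $\Psi=\psi_{\rm per}\prod_ih(x_i)$, where $\psi_{\rm per}$ is the periodic extension of $\psi$. By the second property, $\Psi$ is normalized and has density $\varrho_Lh^2$, where $\varrho_L=N/L^3$. Its kinetic energy exceeds that of $\psi$ by at most $CN/d^2$.

Let $G=L^{-3}h^2*h^2$. Then $0\le G\le1$, and $G\to1$ pointwise. By translation invariance, a pair potential $V$ has the same expectation in $\Psi$ as the periodization of $GV$ has in $\psi$. We estimate the pair energy of $\Psi$ minus the direct energy of $\varrho_Lh^2$, separately for $v$ and $W$.

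Since $v\ge0$, its contribution is at most the interaction part of $\langle H^{\rm per}\rangle_\psi$ plus $o(L^3)$. For $W$ the direct energy cancels the term $k=0$, and the contribution is at most
$$\frac1{2L^3}\sum_{k\ne0}\widehat{GW}(k)\|\rho_k\psi\|^2 .$$

We claim that $\widehat{GW}=(2\pi)^{-3}\hat G*\hat W\lesssim\hat W$. With $\mu(s)=L/(1+L^2s^2)$, we have
$$0\le\hat G(l)\lesssim\mu(l_1)\mu(l_2)\mu(l_3)(1+d|l|)^{-2}.$$
The region $|k-l|\ge|k|/2$ of the convolution contributes $\lesssim\hat W(k)$. In the complementary region some coordinate, say $l_1$, satisfies $|l_1|\ge|k|/4$. Using $\hat W(k-l)\le4\pi\alpha|k-l|^{-2}$ and integrating over $l_1$, we bound this part by
$$\frac{C\alpha}{Lk^2(1+d|k|)^2}\int_{\mathbb R^2}\frac{\mu(l_2)\mu(l_3)}{|k_\perp-l_\perp|}\,dl_\perp\lesssim\frac\alpha{k^2(1+d|k|)^2}.$$
This is $\lesssim\hat W(k)$ as soon as $d\ge1/\alpha$.

It remains to neutralize the boundary layer (compare [13]). Take a concentric cube $\Lambda'$ with side in $[L+4d,L+5d]$ such that $\varrho_L|\Lambda'|$ is an integer. Divide it into equal cubic cells with side in $[4d,5d]$. The deficit $\varrho_L(1_{\Lambda'}-h^2)$ is supported in the $O(L^2/d^2)$ boundary cells. Each of these contains a slab of thickness $d$ on which $h=0$.

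Round the deficit of each cell up or down to an integer, keeping the total fixed. Place that many additional electrons in the slab, with smooth orbitals in disjoint balls of a fixed radius. Their kinetic energy is $O(dL^2)$.

The total potential energy is now bounded by the quantity estimated above plus the direct energy of the mean net charge. This charge density is bounded and supported in the boundary cells, and its integral over each cell has modulus at most one. Its cell averages have Coulomb energy $O(L^3/d^4)$. By Poincaré's inequality in each cell, the rest has Coulomb energy $O(d^3L^2)$. All these errors are $o(L^3)$. A final dilation by a factor $1+o(1)$ turns $\varrho_L$ into $\varrho_0$. ∎

### 2.4 Periodic trial state

Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For each scale $q\le1/2$ put
$$\delta_q=q^{3/4}m^{1/4},\qquad U_q=\hat v\,1_{k\sim q},\qquad f_{q,t}=e^{-t\omega}\,\chi\Big(\frac\omega{10\delta_q}\Big)\Big(1-\chi\Big(\frac\omega{8q}\Big)\Big).$$
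By (2.5), the last factor equals one on all modes occurring in $Q[U_q,1]$. Define
$$R=\sum_{q\le1/2}\int_0^\infty Q[U_q,f_{q,t}]\,dt,\qquad\tilde Q=\sum_{q\le1/2}Q[U_q,f_{q,0}].$$
Then $[R,H_0]=\tilde Q$. This is the first order scattering equation for a pair of electrons in the Fermi sea, with our cutoffs. The trial state is
$$\psi=\frac{e^{-R^*}\Omega}{\|e^{-R^*}\Omega\|},\qquad e^{-R^*}=\prod_{\{r,r'\}}(1-J_{rr'}). \tag{2.11}$$
The product runs over all pairs of electrons in the Fermi sea, and $J_{rr'}$ is the part of $R^*$ that scatters the pair $\{r,r'\}$. The product formula holds because these operators commute and have vanishing squares.

The vector $\psi$ is translation invariant and has the same particle number as $\Omega$. It contains no momenta with $|p|>2$ and no excitations with $\omega<10m$. In particular, $b_k\psi=0$ for $|k|<m$. Since $[c_p,R^*]=-R_p^*$ commutes with $R^*$, we have
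$$c_p\psi=R_p^*\psi. \tag{2.12}$$
This identity replaces an estimate of the denominator in (2.11).

**Lemma 6.** *If $g$ is small enough, the state (2.11) satisfies $n\lesssim\alpha^2L^3/m$.*

*Proof.* We use (2.12), Lemma 3 and the bound $|f_{q,t}|\le e^{-t\delta_q}$. They give
$$\sqrt n\lesssim\sum_q\frac1{\delta_q}\Big(\alpha\sqrt{qL^3}+\frac\alpha q\sqrt n\Big)\lesssim\alpha\sqrt{L^3/m}+g\sqrt n .$$
Since $n$ is finite, the last term can be absorbed on the left. ∎

The next lemma controls the charge fluctuations of the excitations, including those of arbitrarily long wavelength.

**Lemma 7.** *For $g$ as in Lemma 6, the state (2.11) satisfies*
$$Y:=L^{-3}\sum_{0<|l|\le4}\frac\alpha{l^2}\big(\|b_l\psi\|^2+\|D_l\psi\|^2\big)\lesssim\alpha^2L^3 .$$

*Proof.* By Lemmas 2(b) and 6, the terms with $b_l$ contribute $\lesssim\sum_q(\alpha/q)n\lesssim g\alpha^2L^3$.

We have $D_l\Omega=0$, and $[D_l,R^*]$ is a polynomial in the $c_p^*$. Hence $D_l\psi=[D_{-l},R]^*\psi$. Fix $q$ and $t$, and abbreviate $\delta=\delta_q$, $f=f_{q,t}$, $f^+=fP^\perp$, $f^-=fP$ and $A=Q[U_q,f]$. Then
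$$[D_l,A]=L^{-3}\sum_kU_q(k)[D_l,b_k^f]\,b_{-k}^f,\qquad[D_l,b_k^f]=d\Gamma\big(PS_lf^-S_kf^+-f^-S_kf^+S_lP^\perp\big). \tag{2.13}$$

Consider first operators of the form
$$C_l=L^{-3}\sum_kU_q(k)\,d\Gamma(f^-S_kf_2S_lf_1)\,b_{-k}^f,$$
where $|f_1|,|f_2|\le1$ and $f_1$ is supported on at most $\nu L^3$ particle modes. Explicitly,
$$C_l=\sum_pf_2(p)f_1(p+l)\,K_p\,c_{p+l},\qquad K_p=L^{-3}\sum_kU_q(k)f^-(p-k)\,c_{p-k}b^f_{-k}.$$
We apply Lemma 1 first to $C_l^*\psi$ and then to $K_p^*\psi$. Together with Lemma 2(b) and $n\lesssim q^3L^3$, this gives
$$L^{-3}\sum_l\|C_l^*\psi\|^2\lesssim\nu q\Big(\frac\alpha{q^2}\Big)^2L^{-3}\sum_{k\sim q}\|(b_k^f)^*\psi\|^2\lesssim\nu\,\alpha^2q\,e^{-2t\delta}L^3. \tag{2.14}$$
The same bound holds with $d\Gamma(f_1S_lf_2S_kf^+)$ in the definition of $C_l$, if $f_1$ is supported on at most $\nu L^3$ hole modes.

*The case $|l|\ge\delta$.* For $s\le|l|<2s$ with $s\le4$, both terms of (2.13) have the above form, with $\nu\lesssim q+s$. Summing over $s=2^j\delta$ with the weight $\alpha/s^2$ produces the factor
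$$\sum_s\alpha(q+s)/s^2\lesssim\alpha q/\delta^2 .$$

*The case $|l|<\delta$.* Here the particle and hole contributions cancel to leading order. On the support of $f$ we have $\omega\ge10\delta$ and $|p|\le3$, so a shift by $l$ does not cross the Fermi sphere. The projections in (2.13) can thus be omitted. Since $S_l$ and $S_k$ commute,
$$[D_l,b_k^f]=d\Gamma\big([S_l,f^-]S_kf^++f^-S_k[S_l,f^+]\big).$$

Write $f^+(p)=\varphi(p^2)$ with $\varphi(s)=\int\hat\varphi(\tau)e^{i\tau s}d\tau$. Uniformly in $t$,
$$\int|\tau\hat\varphi(\tau)|\,d\tau\lesssim\big(\|\varphi'\|_2\|\varphi''\|_2\big)^{1/2}\lesssim\delta^{-1}.$$
For $p'=p-l$ we have
$$f^+(p)-f^+(p')=l\cdot(p+p')\int i\tau\hat\varphi(\tau)\int_0^1e^{iu\tau p^2}e^{i(1-u)\tau p'^2}\,du\,d\tau .$$
The left side vanishes unless $p$ is a particle mode with $\omega(p)\le Cq$ and $|p'|\le4$. We may therefore insert these two restrictions on the right.

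It follows that $[S_l,f^+]=\sum_{j=1}^3l_j\int f_2S_lf_1\,d\pi_j$. The complex measures $\pi_j$ do not depend on $l$ and have total variation $\lesssim1/\delta$. They are carried by pairs $(f_1,f_2)$ as in (2.14), with $\nu\lesssim q$. The commutator $[S_l,f^-]$ is treated in the same way. The factors $l_j$ cancel the Coulomb singularity, and we again obtain the factor $\alpha q/\delta^2$.

Combining the two cases,
$$L^{-3}\sum_{0<|l|\le4}\frac\alpha{l^2}\big\|[D_l,A]^*\psi\big\|^2\lesssim\frac{\alpha^3q^2}{\delta_q^2}\,e^{-2t\delta_q}L^3 .$$
We take square roots, integrate over $t$ and sum over $q$. Since $\alpha^3q^2/\delta_q^4=g\alpha^2m/q$, the sum is geometric, and the lemma follows. ∎

### 2.5 Final upper bound

Let $Q=Q[\hat v\,1_{m\le|k|\le4},1]$. For $|k|>4$ we have $\|\rho_k\psi\|^2=N=|\mathcal L_k|$, and for $|k|<m$ we have $b_k\psi=0$. Hence (2.2) gives
$$\langle H^{\rm per}\rangle_\psi\le\langle H^{\rm per}\rangle_\Omega+\langle H_0\rangle_\psi+2\operatorname{Re}\langle Q\rangle_\psi+CY .$$
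By (2.3) and (2.12), $\langle H_0\rangle_\psi=-\langle\tilde Q\rangle_\psi$.

Let $A$ be $Q$ or $\tilde Q$. Using (2.3) with $w=1$ and then (2.12), we find $\langle A\rangle_\psi=-\frac14\sum_p\langle A_pR_p^*\rangle_\psi$. Now (2.4) and Lemmas 3 and 6 imply
$$\big|\langle A\rangle_\psi+\langle AR^*\rangle_\Omega\big|\le\|A\|_\psi\|R\|_\psi\lesssim n\sum_q\frac\alpha q\sum_{q'}\frac\alpha{q'\delta_{q'}}\lesssim\alpha^2L^3 .$$

We evaluate $\langle AR^*\rangle_\Omega$ by (2.9). By Lemma 4 the exchange term is $O(\alpha^2)$. The direct term differs from the last integral in that lemma in three ways, each costing $O(\alpha^2)$.

1. A region contained in $|k|\ge1/2$ is omitted.
2. The function $4\pi\alpha/k^2$ is replaced by $\hat v$. The relative error is $\lesssim\alpha^2/k^2$.
3. The cutoffs $\chi$ are present. At scale $q$ they affect only sets of $p$ or $p'$ of volume $\lesssim\delta_q$. By the first claim of Lemma 4 they change $I(k)$ by $\lesssim\delta_q$, for a total of $\alpha^2\sum_q\delta_q/q\lesssim\alpha^2$.

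Thus $\langle AR^*\rangle_\Omega=(c_*\alpha^2\sigma+O(\alpha^2))L^3$ for both choices of $A$, and
$$\langle H^{\rm per}\rangle_\psi\le\langle H^{\rm per}\rangle_\Omega-c_*\alpha^2\sigma L^3+O(\alpha^2L^3).$$

For $|k|\le4$ we have $\|\rho_k\psi\|^2\lesssim N+\|b_k\psi\|^2+\|b_{-k}\psi\|^2+\|D_k\psi\|^2$. Therefore
$$L^{-3}\sum_{k\ne0}\hat W(k)\|\rho_k\psi\|^2\lesssim\alpha^2N+Y\lesssim\alpha^2L^3 .$$
Lemma 5(b) and (2.10) now give the upper bound in (2.1).

### 2.6 Lower bound

From now on $\psi$ is any normalized vector of finite energy with $N=\varrho_0L^3+o(L^3)$ particles. Split $\hat v=\hat v_1+\hat v_2$ with $\hat v_2=4\pi\alpha/(k^2+1)$. Then $\hat v_1\ge0$ and $\int\hat v_1\lesssim\alpha$, while $v_2\ge0$ and $\int v_2=4\pi\alpha$.

Let $U=\hat v$ for $|k|\ge m$ and $U=\hat v_2$ for $|k|<m$. We redefine
$$Q=Q[U,1],\qquad R=\int_0^\infty Q[U,e^{-t\varepsilon}]\,dt .$$
By (2.3), $Q=-\sum_p\varepsilon(p)R_pc_p$. We shall use twice the estimate
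$$\sum_{q\le1}\frac\alpha{q^2}(1+q\sigma)\frac qm\lesssim g+\frac{\alpha\sigma^2}m\lesssim g. \tag{2.15}$$

**Lemma 8.** *We have*
$$\langle H^{\rm per}\rangle_\psi\ge\langle H^{\rm per}\rangle_\Omega+\sum_p\varepsilon(p)n_p+2\operatorname{Re}\langle Q\rangle_\psi-C\big(gM+\alpha n+\alpha m^2L^3\big)-o(L^3).$$

*Proof.* The kinetic energies of $\psi$ and $\Omega$ differ by $\sum_p\varepsilon(p)n_p-\alpha n+o(L^3)$.

For the part of $v_1$ with $|k|<m$ we use $\|\rho_k\psi\|^2\ge0$. Since $\|\rho_k\Omega\|^2=|\mathcal L_k|\lesssim mL^3$ for such $k$, this costs $C\alpha m^2L^3$.

For the part of $v_1$ with $|k|\ge m$ we use (2.2) and drop the first square. The terms $\theta_k$ cost $C\alpha n$. The terms $\|b_k\psi\|^2$ at scales $q\le1$ cost $CgM$, by Lemma 2(c) and (2.15). Those with larger $k$ cost $C\alpha n$, by Lemma 2(a).

For $v_2$ we restore the mode $k=0$, which changes the energy difference by $o(L^3)$, and work in position space. Suppressing spins, write $a_x=u_x+w_x^*$, where $u_x$ annihilates particles and $w_x$ annihilates holes. Note that $\|w_x\|\lesssim1$. We normal order the interaction with respect to $\Omega$.

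The constant term is the expectation in $\Omega$. The quadratic terms are diagonal in $p$, with coefficients bounded by $C\alpha$. The terms with four annihilation or four creation operators are $Q[\hat v_2,1]$ and its adjoint. The other quartic terms are of three kinds.

- The term without $w$ has expectation $\frac12\iint v_2^{\rm per}(x-y)\|u_xu_y\psi\|^2\ge0$.
- The terms with one factor $w$ or $w^*$ are bounded by $C\iint v_2^{\rm per}(x-y)\|u_xu_y\psi\|\,\|u_x\psi\|$. They are absorbed by the preceding term at a cost $C\alpha n$.
- Each remaining term can be ordered with a creation operator on the left, an annihilation operator on the right, and two bounded hole operators in between. Such a term is bounded by $C\alpha n$. ∎

**Lemma 9.** *We have $X:=\sum_{p,p'}\varepsilon(p)\|R_{pp'}\psi\|^2\lesssim gM+\alpha n$.*

*Proof.* Let $A(t)=Q[U,e^{-t\varepsilon}]$. By (2.6) and the Cauchy–Schwarz inequality in $t$,
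$$X\le2\sum_{p,p'}\int_0^\infty e^{-t(\varepsilon(p)+\varepsilon(p'))}\Big(\|A(t)^{\rm dir}_{pp'}\psi\|^2+\|A(t)^{\rm cr}_{pp'}\psi\|^2\Big)dt .$$
We note that
$$L^{-3}\sum_{|p|\le2}\varepsilon(p)^{-1}\lesssim\sigma,\qquad L^{-3}\sum_kU(k)^2\lesssim\alpha^2/m. \tag{2.16}$$

For the crossed part we drop $e^{-t\varepsilon(p')}$ and apply (2.7). The modes with $|p|\le2$ are summed by (2.16). For $|p|>2$ we have $\varepsilon(p)\ge1$, and $r$ in (2.7) is one of the $\lesssim L^3$ hole modes. The total is $\lesssim(\alpha^2\sigma/m)n\le\alpha n$.

Up to a constant factor, the direct part equals
$$\int_0^\infty L^{-3}\sum_kU(k)^2\,\big\|b_{-k}^{e^{-t\varepsilon}}\psi\big\|^2\;L^{-3}\sum_{p\in\mathcal L_k}e^{-t(\varepsilon(p)+\varepsilon(p-k))}\,dt .$$
By the two bounds of Lemma 2(c), a scale $q\le1$ contributes at most
$$C\Big(\frac\alpha{q^2}(1+q\sigma)\Big)^2\frac qm\,M .$$
Since $\alpha q^{-2}(1+q\sigma)\lesssim1$, these terms sum to $\lesssim gM$ by (2.15).

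For all other $k$ we have $U\lesssim\alpha$. Keeping only the exponential factor of the hole, and using Lemma 2(a) and (2.16), we bound their contribution by $C\alpha^2\sigma n\le\alpha n$. ∎

We now complete the square that vanishes on states obeying (2.12), retaining a small part of the kinetic energy. Let $\gamma(p)=\frac12\min\{\varepsilon(p),m\}$. Since $\varepsilon^2/(\varepsilon-\gamma)\le\varepsilon+2\gamma$,
$$2|\langle Q\rangle_\psi|\le\sum_p(\varepsilon(p)-\gamma(p))\,n_p+\sum_p(\varepsilon(p)+2\gamma(p))\|R_p^*\psi\|^2 .$$
Taking $A=B=R_p$ in (2.4) and dropping the two negative terms gives
$$\|R_p^*\psi\|^2\le\|R_p^*\Omega\|^2+\sum_{p'}\|R_{pp'}\psi\|^2 .$$
Moreover, $\sum_p\varepsilon(p)\|R_p^*\Omega\|^2=\langle QR^*\rangle_\Omega$ and $\sum_p\|R_p^*\Omega\|^2=4\|R^*\Omega\|^2$. Consequently,
$$\sum_p\varepsilon(p)n_p+2\operatorname{Re}\langle Q\rangle_\psi\ge\tfrac12M-2X-\langle QR^*\rangle_\Omega-4m\|R^*\Omega\|^2. \tag{2.17}$$

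The coefficient of $R$ in (2.9) is $U(k)/(\lambda+\lambda'+4\alpha)$. The exchange terms are negative and can be dropped for an upper bound. The region $|k|<m$, where $U\lesssim\alpha$, contributes $O(\alpha^2)$. Lemma 4 thus gives
$$\langle QR^*\rangle_\Omega\le\big(c_*\alpha^2\sigma+O(\alpha^2)\big)L^3 .$$
From $(\lambda+\lambda')^2\ge\lambda\lambda'$ and the first claim of that lemma we also get
$$\|R^*\Omega\|^2\lesssim L^3\int U^2\lesssim\alpha^2L^3/m .$$

Combining (2.17) with Lemmas 8 and 9, we find a universal constant $C_0$ such that
$$\langle H^{\rm per}\rangle_\psi\ge\langle H^{\rm per}\rangle_\Omega-c_*\alpha^2\sigma L^3+\big(\tfrac12-C_0g\big)M-C_0\alpha n-O(\alpha^2L^3). \tag{2.18}$$

### 2.7 Choice of parameters

Fix $g$ so small that Lemma 6 holds and $C_0g\le\frac14$. The two state-dependent terms on the right of (2.18) are then bounded below by
$$\sum_p\Big(\tfrac14\min\{\varepsilon(p),m\}-C_0\alpha\Big)n_p .$$
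For small $\alpha$ we have $m\ge4C_0\alpha$, so a coefficient can be negative only if $\omega(p)\le4C_0\alpha$. There are $\lesssim\alpha L^3$ such modes, and $n_p\le1$. The sum is therefore at least $-C\alpha^2L^3$.

With Lemma 5(a) and (2.10), this gives the lower bound in (2.1). The upper bound was proved in Section 2.5. Multiplying (2.1) by $k_F^2/\varrho_0$ and using $\sigma=-\ln r_s+O(1)$, we obtain Theorem 1. ∎

## References

1. V. Bach, *Error bound for the Hartree–Fock energy of atoms and molecules*, Commun. Math. Phys. 147 (1992), 527.
2. N. Benedikter, S. Lill, M. Porta, B. Schlein, *Upper bound on the correlation energy of a dense Fermi gas in the thermodynamic limit*, arXiv:2610.25262.
3. N. Benedikter, P. T. Nam, M. Porta, B. Schlein, R. Seiringer, *Correlation energy of a weakly interacting Fermi gas*, Invent. Math. 225 (2021), 885.
4. M. R. Christiansen, C. Hainzl, P. T. Nam, *The Gell-Mann–Brueckner formula for the correlation energy of the electron gas: a rigorous upper bound in the mean-field regime*, Commun. Math. Phys. 401 (2023), 1469.
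5. M. R. Christiansen, C. Hainzl, P. T. Nam, *The correlation energy of the electron gas in the mean-field regime*, arXiv:2405.01386.
6. F. Coester, H. Kümmel, *Short-range correlations in nuclear wave functions*, Nucl. Phys. 17 (1960), 477.
7. M. Falconi, E. L. Giacomelli, C. Hainzl, M. Porta, *The dilute Fermi gas via Bogoliubov theory*, Ann. Henri Poincaré 22 (2021), 2283.
8. M. Gell-Mann, K. A. Brueckner, *Correlation energy of an electron gas at high density*, Phys. Rev. 106 (1957), 364.
9. E. L. Giacomelli, C. Hainzl, P. T. Nam, R. Seiringer, *The Huang–Yang conjecture for the low-density Fermi gas*, arXiv:2505.22340.
10. F. Golse, P.-L. Lions, B. Perthame, R. Sentis, *Regularity of the moments of the solution of a transport equation*, J. Funct. Anal. 76 (1988), 110.
11. G. M. Graf, J. P. Solovej, *A correlation estimate with applications to quantum systems with Coulomb interactions*, Rev. Math. Phys. 6 (1994), 977.
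12. C. Hainzl, M. Porta, F. Rexze, *On the correlation energy of interacting fermionic systems in the mean-field regime*, Commun. Math. Phys. 374 (2020), 485.
13. M. Lewin, E. H. Lieb, R. Seiringer, *Floating Wigner crystal with no boundary charge fluctuations*, Phys. Rev. B 100 (2019), 035127.
14. E. H. Lieb, H. Narnhofer, *The thermodynamic limit for jellium*, J. Stat. Phys. 12 (1975), 291.
15. W. Macke, *Über die Wechselwirkungen im Fermi-Gas*, Z. Naturforsch. 5a (1950), 192.
16. S. Mayer, R. Seiringer, *The free energy of the two-dimensional dilute Bose gas. II. Upper bound*, J. Math. Phys. 61 (2020), 061901.
17. D. W. Robinson, *The Thermodynamic Pressure in Quantum Statistical Mechanics*, Lecture Notes in Physics 9, Springer (1971).
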